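\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathfrak X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\ddc}{\frac{\sqrt{-1}}{2\pi}\partial\bar\partial}

\begin{document}
\title[Complete Families of Calabi-Yau Manifolds]{Complete Families of
Calabi-Yau Manifolds and BCOV Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
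We construct non-isotrivial complete families of smooth, simply connected
Calabi-Yau manifolds in every dimension at least three. Fang and Lu showed by
means of the BCOV torsion that there is no such family of three-folds with Euler
characteristic greater than $-24$. We give a two-dimensional one with Euler
characteristic $-24$, so their bound is sharp. It follows that the Hodge line
bundle on Calabi-Yau moduli need not be flat, contrary to a prediction from
physics. In every dimension at least four we also find a Calabi-Yau manifold
such that any finite subset of its moduli space lies on a complete curve.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

By a Calabi-Yau $n$-fold, $n\geq 3$, we mean a simply connected projective
manifold $X$ with trivial canonical bundle and with $h^{p,0}(X)=0$ for $0<p<n$.
Its Ricci-flat K\"ahler metrics have holonomy $SU(n)$. Once a polarization is
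fixed, the deformations of $X$ form a quasi-projective moduli space $\M$. The
local geometry of $\M$ is well understood through Hodge theory. Much less is
known about its global geometry.

In this paper we study the complete subvarieties of $\M$. The basic question is
whether a Calabi-Yau manifold can vary over a compact base without acquiring any
singularity. For the other manifolds with vanishing first Chern class the answer
is known. Abelian varieties of dimension at least two do so. Complete families
of polarized K3 surfaces were found by Borcherds, Katzarkov, Pantev and
Shepherd-Barron~\cite{BKPS}, and complete families of polarized hyper-K\"ahler
manifolds by Debarre and Macr\`i~\cite{DM}. For Calabi-Yau manifolds we know of
no earlier example, and the known results point the other way.

The first of these is due to Fang and Lu~\cite{FL}. They related the
Weil-Petersson metric $\omega_{WP}$, the generalized Hodge metrics
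$\omega_{H^k}$ and the BCOV torsion $T$ of~\cite{BCOV} by the
identity\footnote{We use~\eqref{FLid} only for families whose Hodge structure
is constant in all degrees other than $n$.}
\begin{equation}\label{FLid}
\sum_{k=1}^n(-1)^k\omega_{H^k}-\ddc\log T=\frac{\chi(X)}{12}\,\omega_{WP},
\end{equation}
and they showed that the Hodge metric satisfies $\omega_H\geq2\omega_{WP}$. They
call $X$ primitive if $\omega_{H^k}=0$ for $k<n$; then $\omega_{H^n}=\omega_H$.
All three-folds are primitive. Integrating~\eqref{FLid}, they concluded that if
$X$ is primitive and $\M$ contains a complete curve, then
\begin{equation}\label{bound}
(-1)^n\chi(X)\geq 24.
\end{equation}
In particular, the moduli space of a three-fold with $\chi(X)>-24$ has no
complete curve. The argument needs primitivity only along the curve.

The second concerns the Hodge line bundle $\lambda$, whose fiber is
$H^0(X,K_X)$ and whose curvature is $\omega_{WP}$. Gomis, Hsin, Komargodski,
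Schwimmer, Seiberg and Theisen~\cite{G} argued from anomalies in conformal field
theory that the K\"ahler class of the moduli space vanishes. Donagi, Macerato and
Sharpe~\cite{DMS} took this as the prediction that $\lambda$ is flat, so that
$\omega_{WP}$ has a global potential, and they proved it for several three-folds.
See~\cite[\S4]{Sh} for a recent account. The prediction would exclude complete
curves whatever the Euler characteristic.

Our main result is that complete families exist, and that they exist already in
the case of equality in~\eqref{bound}.

\begin{theorem}\label{main}
For every $n\geq3$ there is a smooth projective family $\X\to B$ of polarized
Calabi-Yau $n$-folds over a smooth projective surface $B$ with the following
properties.
\begin{enumerate}
\item The image of $B$ in $\M$ is a complete surface, and $c_1(\lambda)^2>0$
on $B$.
\item The fibers have Euler characteristic $(-1)^n\,24$.
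\item The Hodge structure of the fibers is constant in every degree $k\neq n$.
In particular $\omega_{H^k}=0$ on $B$ for $k<n$.
\end{enumerate}
For $n=3$ the fibers have $h^{1,1}=14$ and $h^{2,1}=26$.
\end{theorem}

Thus the theorem of Fang and Lu is sharp for three-folds. In higher dimensions
it is sharp when primitivity is required along the subvariety; we do not claim
that these examples are primitive on all of $\M$. Theorem~\ref{main} also
disproves the flatness of the Hodge line bundle.

\begin{corollary}\label{flat}
For the manifolds of Theorem~\ref{main}, $c_1(\lambda)\neq0$ in $H^2(\M,\Q)$.
The bundle $\lambda$ is neither torsion nor flat, and $\omega_{WP}$ has no global
potential. On the surface $B$ we have $\omega_H=2\omega_{WP}$, and the BCOV
torsion is constant.
\end{corollary}

Fang and Lu deduced from~\eqref{bound} that $\M$ is not compact for non-rigid
three-folds with $\chi>-24$. This weaker conclusion does survive in the borderline
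case.

\begin{proposition}\label{noncompact}
The moduli space of a polarized Calabi-Yau three-fold with $\chi=-24$ is not
compact.
\end{proposition}

Our second theorem shows that complete curves need not be confined to special
loci. Let $M_4^\circ$ be the coarse moduli space of non-hyperelliptic curves of
genus four.

\begin{theorem}\label{four}
For every $n\geq3$ there are a polarized Calabi-Yau $n$-fold $X$ with moduli
space $\M$, a normal irreducible variety $B$, and finite morphisms
\[
\M\xleftarrow{\ \mu\ }B\xrightarrow{\ \rho\ }M_4^\circ
\]
with $\rho$ surjective. If $n\geq4$, then $\mu$ is surjective as well. If $n=3$,
then $h^{1,1}(X)=9$ and $h^{2,1}(X)=33$.
\end{theorem}

\begin{corollary}\label{connect}
For every $n\geq4$ there is a polarized Calabi-Yau $n$-fold whose moduli space
$\M$ has dimension nine and has the following property: every finite subset of
$\M$ lies on an irreducible complete curve. All plurisubharmonic functions on
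$\M$ are constant, and so are all holomorphic functions.
\end{corollary}

On such a moduli space the BCOV torsion is determined by its complex Hessian
$\ddc\log T$ up to a constant factor, with no boundary conditions.

The individual manifolds in these theorems are not new. They are of
Borcea-Voisin type, built from a K3 surface with a non-symplectic automorphism
of order three. Such three-folds were studied by Rohde~\cite{Ro} and by Cattaneo
and Garbagnati~\cite{CG}, and their higher dimensional analogues by
Burek~\cite{Bu}. The resolution we use is that of Cynk and Hulek~\cite{CH}. The
K3 surfaces occur in the classification of Artebani and Sarti~\cite{AS}; see
also~\cite{MOT}. Those of Theorem~\ref{four} are Kond\=o's~\cite{Kon}.

What is new is that these manifolds can be moved over a complete base. The K3
surface is a triple cover of a rational surface, and we keep the branch curve
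smooth while letting the pair vary. In Theorem~\ref{main} the branch curve is a
fixed plane quartic together with a moving line, and the two are separated by
blowing up. In Theorem~\ref{four} it is a moving curve of genus four. In both
cases the natural projective model of the K3 surface does become singular, but
only at points which the automorphism moves, and these singularities can be
resolved simultaneously.

None of our moduli spaces is shown to be compact. Whether a non-rigid Calabi-Yau
manifold can have a compact moduli space remains open.

\section{Automorphisms of Order Three}\label{sec2}

Let $(X,L)$ be a polarized Calabi-Yau $n$-fold. The group ${\rm Aut}(X,L)$ is
finite, and the polarized deformations of $X$ form a separated Deligne-Mumford
stack. We write $\M$ for the connected component of its coarse moduli space which
contains $X$; it is quasi-projective~\cite{Vi}. Since $h^{0,2}=0$, the
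polarization extends to every small deformation of $X$. By the theorem of Bogomolov,
Tian and Todorov~\cite{Ti,To} the stack is smooth. Hence $\M$ is normal and
irreducible, and
\begin{equation}\label{dim}
\dim\M=h^1(X,T_X)=h^{n-1,1}(X).
\end{equation}

A \emph{family} is a smooth projective morphism with connected fibers onto a
normal irreducible quasi-projective variety $B$. If the fibers of $\X\to B$ have
trivial canonical bundle, then $\omega_{\X/B}$ is the pull-back of a line bundle
$\lambda(\X)$ on $B$.

Put $\zeta=e^{2\pi\sqrt{-1}/3}$. Let $E=\C/\Z[\zeta]$, and let $\beta$ be the
multiplication by $\zeta$ on $E$. It has three fixed points.

\begin{definition}
Let $X$ be a projective manifold with trivial canonical bundle, and let $\alpha$
be an automorphism of order three with non-empty fixed locus $X^\alpha$. We call
$(X,\alpha)$ admissible if at each fixed point the eigenvalues of $d\alpha$ are
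\[
(\zeta,1,\dots,1)\qquad\text{or}\qquad(\zeta^2,\zeta^2,1,\dots,1).
\]
An admissible family is a family with an automorphism over the base which makes
each fiber admissible.
\end{definition}

In both cases the determinant is $\zeta$, so $\alpha$ multiplies the holomorphic
volume form by $\zeta$. The next lemma is a relative form of the construction of
Cynk and Hulek~\cite[\S3]{CH}. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{step}
Let $(\X,\alpha)$ be an admissible family over $B$. Let $\X'$ be the blow-up of
$(\X\times E)/\langle(\alpha,\beta^{-1})\rangle$ along the reduced image of
$\X^\alpha\times E^\beta$, and let $\alpha'$ be induced by $(\alpha,1)$. Then
$(\X',\alpha')$ is an admissible family over $B$, the blow-up is a crepant
resolution on each fiber, and $\lambda(\X')\cong\lambda(\X)$.
\end{lemma}

Let $(\cS,\alpha)$ be an admissible family of K3 surfaces over $B$. Put
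$(\X_2,\alpha_2)=(\cS,\alpha)$ and $(\X_{j+1},\alpha_{j+1})=(\X_j',\alpha_j')$.
We obtain a family $\X_n\to B$ of relative dimension $n$, with
\begin{equation}\label{lam}
\lambda(\X_n)\cong\lambda(\cS).
\end{equation}
Let $S$ and $X$ be the fibers of $\cS$ and $\X_n$ over a point of $B$. Put
$m=n-2\geq1$ and
\[
Y=S\times E^m,\qquad
G=\{a=(a_0,\dots,a_m)\in(\Z/3)^{m+1}:\ \textstyle\sum a_i=0\}.
\]
The element $a$ acts on $Y$ by $(\alpha^{a_0},\beta^{a_1},\dots,\beta^{a_m})$,
and it preserves the volume form. By induction, $X$ is a crepant resolution of
$Y/G$.

\begin{proposition}\label{hodge}
Suppose that $S^\alpha$ consists of a connected curve $C$ of genus $g$ and
finitely many points, and put $e=\chi(S^\alpha)$. Then $X$ is a Calabi-Yau
$n$-fold, and the following hold.
\begin{enumerate}
\item For $k\neq n$, the Hodge structure $H^k(X,\Q)$ is a direct sum of Tate
twists of $\Q$ and of $H^1(C,\Q)$.
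\item $h^{n-1,1}(X)=7-e/3$ if $n\geq4$, and $h^{2,1}(X)=7-e/3+6g$ if $n=3$.
\item $\chi(X)=8^me+\frac19(24-e)\bigl(8^m+8(-1)^m\bigr)$.
\end{enumerate}
\end{proposition}

{\bf Proof.} Write $Y/G=(S\times\C^m)/\Gamma$ with
$\Gamma=\Z[\zeta]^m\rtimes G$. The group $\Gamma$ is generated by the maps which
act by $\alpha$ on $S$, by $z\mapsto\zeta^2z+c$ with $c\in\Z[\zeta]$ on one factor
$\C$, and trivially on the others. Each of them has a fixed point. So $Y/G$ is
simply connected, by Armstrong's theorem~\cite{Ar}. Resolving quotient
singularities does not change the fundamental group~\cite[Theorem 7.8]{Ko}. Hence
$X$ is simply connected.

By Yasuda's theorem~\cite{Ya}, the cohomology of a crepant resolution of a
projective variety with Gorenstein quotient singularities has the same Hodge
structure as the orbifold cohomology. In our case this reads
\begin{equation}\label{orb}
H^k(X,\Q)\cong\bigoplus_{a\in G}\ \bigoplus_{F\subset Y^a}
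H^{k-2w}(F,\Q)^G(-w).
\end{equation}
Here $F$ runs over the components of $Y^a$, and $w=\sum r_j$, where the
eigenvalues of $a$ along $F$ are $e^{2\pi\sqrt{-1}\,r_j}$ with $0\leq r_j<1$. The
number $w$ is an integer, and $w\geq1$ if $a\neq0$.

We first look at the factors. The invariant cohomology of $S$ under $\alpha$ and
that of $E$ under $\beta$ are sums of Tate twists of $\Q$. The $\zeta$-eigenspaces
are $H^{2,0}(S)\oplus H^{1,1}(S)_\zeta$ and $H^{1,0}(E)$. If $H^2(S)^\alpha$ has
rank $r$, the Lefschetz formula gives $e=2+r-(22-r)/2$. Therefore
\begin{equation}\label{h11}
\dim H^{1,1}(S)_\zeta=\tfrac12(22-r)-1=7-e/3.
\end{equation}

The term $a=0$ of~\eqref{orb} is the sum of three tensor products: that of the
invariant parts of all the factors, that of their $\zeta$-eigenspaces, and the
conjugate of the latter. The first is a sum of Tate twists of $\Q$. The second is
\[
\bigl(H^{2,0}(S)\oplus H^{1,1}(S)_\zeta\bigr)\otimes H^{1,0}(E)^{\otimes m},
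\]
which lies in degree $n$ and has types $(n,0)$ and $(n-1,1)$.

Now let $a\neq0$. Then $F$ is the product of the factors of $Y$ with $a_i=0$, and
of one component of the fixed locus in each of the other factors. The projection
of $G$ to the coordinates with $a_i=0$ is surjective, and the other coordinates
act trivially on $F$. So $H^*(F)^G$ is the tensor product of the invariant
cohomologies of the former factors and the cohomologies of the latter components.
This proves (1). It also shows that $h^{p,0}(X)=0$ for $0<p<n$, so $X$ is
Calabi-Yau.

A term with $a\neq0$ contributes to $h^{n-1,1}$ only if $w=1$ and
$H^{n-2,0}(F)^G\neq0$. Then $F$ has codimension two, so exactly two coordinates of
$a$ are nonzero. If $n\geq4$, then $F$ contains a full factor $S$ or $E$, whose
volume form is not invariant, and there is no contribution. If $n=3$, there are
two elements $a\neq0$, each fixing three copies of $C$ with $w=1$, and they
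contribute $6g$. With~\eqref{h11} this proves (2).

By~\eqref{orb} and the Lefschetz formula,
$\chi(X)=3^{-m}\sum_{a,a'\in G}\chi(Y^a\cap Y^{a'})$. Put
$v_i=(a_i,a_i')\in(\Z/3)^2$. Since $\chi(E)=0$, only the pairs with
$v_1,\dots,v_m\neq0$ contribute. Such a pair has $\chi(Y^a\cap Y^{a'})$ equal to
$24\cdot3^m$ if $v_1+\dots+v_m=0$, and to $e\cdot3^m$ otherwise. There are $8^m$
such pairs. Summing over the nine characters of $(\Z/3)^2$, we find that
$\frac19(8^m+8(-1)^m)$ of them are of the first kind. This proves (3).
\qed

\medskip

We shall also need to recover $S$ from $X$. Put $\tau_2={\rm id}$, and let
$\tau_{j+1}$ be the involution of $\X_{j+1}$ induced by $(\tau_j,-1)$. By induction
it is well defined and commutes with $\alpha_{j+1}$.

\begin{lemma}\label{recover}
The fixed locus of $\tau_n$ in $\X_n$ has a connected component which is
preserved by $\alpha_n$ and is equivariantly isomorphic to $(\cS,\alpha)$ over
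$B$.
\end{lemma}

{\bf Proof.} Let $q\in E$ be a point of order two. It is not fixed by $\beta$. Hence,
for a small disk $U$ around $q$, the product $\X_j\times U$ embeds in
$\X_{j+1}$ as an open set. On this set $\alpha_{j+1}=(\alpha_j,1)$ and
$\tau_{j+1}=(\tau_j,-1)$, and $q$ is the only fixed point of $-1$ in $U$. The lemma
follows by induction.
\qed

\section{Plane Quartics and BCOV Torsion}\label{sec3}

Fix a smooth quartic curve $C\subset\PP^2$, and let $\check\PP^2$ be the plane of
lines. The set
\[
\{(l,p_1,\dots,p_4)\in\check\PP^2\times C^4:\ l\cdot C=p_1+\dots+p_4\}
\]
is finite and surjective over $\check\PP^2$. Pull it back by the map
$\check\PP^2\to\check\PP^2$ which cubes the coordinates, and let $B$ be a
projective resolution of a two-dimensional component of the result. We get
morphisms $l:B\to\check\PP^2$ and $p_i:B\to C$, with $l$ generically finite, and a
divisor class $\eta$ on $B$ such that
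\begin{equation}\label{eta}
l^*\mathcal O(1)=\mathcal O(3\eta),\qquad\eta^2>0.
\end{equation}
We use the same letter for a divisor class and its pull-backs, and $H$ denotes
the class of a line in $\PP^2$.

\begin{lemma}\label{separate}
There is a family $\cZ\to B$ of four-fold blow-ups of $\PP^2$, containing two
disjoint divisors $\cC\cong C\times B$ and $\cL$, such that $\cL\to B$ is a
$\PP^1$-bundle and
\[
\cC\sim4H-\cE,\qquad\cL\sim H+3\eta-\cE,\qquad K_{\cZ/B}\sim-3H+\cE.
\]
Here $\cE$ is the sum of the total transforms of the four exceptional divisors.
\end{lemma}

{\bf Proof.} Start with $\cZ_0=\PP^2\times B$, the divisor $\cC_0=C\times B$, and
the moving line $\cL_0$, which has class $H+3\eta$. Let $P_i\subset C\times B$ be
the graph of $p_i$. Then $\cL_0|_{\cC_0}=P_1+\dots+P_4$, because both sides are
effective divisors without vertical components and they agree on the general fiber.

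Suppose that we have a family $\cZ_{i-1}\to B$ containing divisors
$\cC_{i-1}\cong\cC_0$ and $\cL_{i-1}\cong\cL_0$, with
\[
\cL_{i-1}|_{\cC_{i-1}}=P_i+\dots+P_4.
\]
Regard $P_i\subset\cC_{i-1}$ as a section of $\cZ_{i-1}\to B$, and blow it up. The
result $\cZ_i$ is again smooth and projective over $B$. Let $\cE_i$ be the
exceptional divisor. The section lies in both $\cC_{i-1}$ and $\cL_{i-1}$, which
are smooth of relative dimension one. So their strict transforms $\cC_i$ and
$\cL_i$ are isomorphic to them, and are obtained from the total transforms by
subtracting $\cE_i$. As $\cE_i|_{\cC_i}=P_i$, we get
$\cL_i|_{\cC_i}=P_{i+1}+\dots+P_4$. After four steps the two divisors are
disjoint, and the classes are as stated.
\qed

\medskip

Note that the proof never requires the points $p_i(b)$ to be distinct. This is
why the base can be taken complete.

\begin{proposition}\label{K3quartic}
There is an admissible family $(\cS,\alpha)$ of K3 surfaces over $B$ with
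$\lambda(\cS)=\mathcal O(\eta)$, such that the fixed locus in each fiber is the
disjoint union of $C$ and one point.
\end{proposition}

{\bf Proof.} By Lemma~\ref{separate},
\[
\cC+2\cL\sim3(2H+2\eta-\cE).
\]
Let $\tilde\cS\to\cZ$ be the normalization of the corresponding cyclic triple
cover. Let $t$ be its tautological section, and let $\alpha$ be the deck
transformation with $\alpha^*t=\zeta t$. Near $\cC$ the cover is $t^3=f$, where $f$
is a local equation of $\cC$. Near $\cL$ it is the normalization of $t^3=f^2$,
where $f$ is now a local equation of $\cL$. This normalization is $s^3=f$ with
$s=t^2/f$. The two divisors are disjoint and smooth over $B$, so $\tilde\cS\to B$
is a family. The fixed locus of $\alpha$ consists of the ramification divisors
$\tilde\cC\cong\cC$ and $\tilde\cL\cong\cL$, with normal eigenvalues $\zeta$ and
$\zeta^2$ respectively.

On $\tilde\cS$ we have
\[
\tilde\cC+2\tilde\cL\sim2H+2\eta-\cE,\qquad3\tilde\cL\sim H+3\eta-\cE.
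\]
The ramification formula gives
\begin{equation}\label{can}
\begin{split}
K_{\tilde\cS/B}&\sim-3H+\cE+2\tilde\cC+2\tilde\cL\\
&=-3H+\cE+2(\tilde\cC+2\tilde\cL)-3\tilde\cL+\tilde\cL\ \sim\ \tilde\cL+\eta.
\end{split}
\end{equation}

Each fiber of $\cL$ has self-intersection $1-4=-3$ in its surface. So each fiber of
$\tilde\cL$ is a $(-1)$-curve. By the theorem of Nakano and Fujiki~\cite{FN},
$\tilde\cS$ is the blow-up of a complex manifold $\cS$ along a section of
$\cS\to B$, with exceptional divisor $\tilde\cL$. The map $\cS\to B$ is smooth. It
is also projective. Indeed, if $A$ is relatively ample on $\tilde\cS$ and has degree
$d$ on the fibers of $\tilde\cL$, then $A+d\tilde\cL$ descends to $\cS$, and it is
ample on each fiber by Nakai's criterion.

By~\eqref{can}, $K_{\cS/B}\sim\eta$. A fiber $S$ therefore has trivial canonical
bundle. Since the fibers of $\cZ$ have Euler characteristic $7$,
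\[
\chi(S)=3\cdot7-2\bigl(\chi(C)+\chi(\PP^1)\bigr)-1=24.
\]
Hence $S$ is a K3 surface. The automorphism $\alpha$ descends to $\cS$. It fixes
the contracted curve pointwise with normal eigenvalue $\zeta^2$, so its
differential at the image point is the scalar $\zeta^2$. Thus the family is
admissible.
\qed

\begin{remark}
If $F$ is the equation of $C$, then $S$ is the minimal resolution of the quartic
surface
\[
F(x_0,x_1,x_2)+x_3^3\,l(x_0,x_1,x_2)=0.
\]
Over a point where $l$ is tangent to $C$, the quartic has three rational double
points, and $\alpha$ permutes them. The family of quartics has singular members,
but the fixed locus of $\alpha$ never meets their singular points.
\end{remark}

{\bf Proof of Theorem~\ref{main}.} Let $\X=\X_n$ be obtained from the family of
Proposition~\ref{K3quartic}, and polarize it by any relatively ample line bundle.
By Proposition~\ref{hodge} the fibers are Calabi-Yau $n$-folds. Let $\mu:B\to\M$ be
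the moduli map. By~\eqref{lam} and~\eqref{eta},
\[
\int_B\mu^*\omega_{WP}^2=c_1(\lambda(\X))^2=\eta^2>0.
\]
So $\mu(B)$ has dimension two, and (1) follows.

We have $g=3$ and $e=-4+1=-3$. Proposition~\ref{hodge}(3) gives
\[
\chi(X)=-3\cdot8^m+3\bigl(8^m+8(-1)^m\bigr)=(-1)^n\,24.
\]
For $n=3$ we get $h^{2,1}=8+18=26$, and then $h^{1,1}=h^{2,1}+\chi/2=14$.

Finally, let $k\neq n$. The curve $C$ does not depend on the point of $B$. By
Proposition~\ref{hodge}(1), the Hodge structures $H^k(X_b,\Q)$ fall into countably
many isomorphism classes. On a ball in $B$ the period map in degree $k$ thus takes
countably many values, so it is constant. The form $\omega_{H^k}$ is a sum of
squared norms of the derivatives of the period maps in degrees $k,k-2,\dots$
\cite[\S2]{FL}. Hence it vanishes on $B$ for $k<n$.
\qed

\medskip

{\bf Proof of Corollary~\ref{flat}.} The class $\mu^*c_1(\lambda)=\eta$ is nonzero
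in $H^2(B,\Q)$, and it is represented by $\mu^*\omega_{WP}$. This proves the
assertions on $\lambda$ and $\omega_{WP}$. By parts (2) and (3) of
Theorem~\ref{main}, the identity~\eqref{FLid} on $B$ becomes
\begin{equation}\label{border}
(-1)^n\ddc\log T=\omega_H-2\omega_{WP}.
\end{equation}
The right side is semi-positive and $B$ is compact. By the maximum principle $T$
is constant, and then both sides vanish.
\qed

\medskip

{\bf Proof of Proposition~\ref{noncompact}.} Put $d=h^{2,1}(X)=h^{1,1}(X)+12$, and
suppose that $\M$ is compact. The identity~\eqref{border} now holds on all of
$\M$, so $\omega_H=2\omega_{WP}$ by the maximum principle. By~\cite[\S2]{FL}, the
form $\omega_H-2\omega_{WP}$ is the squared norm of the second fundamental form of
the Hodge bundle $F^2=H^{3,0}\oplus H^{2,1}$. Hence $F^2$ is a flat sub-bundle.

Let $\Lambda=H^3(X,\Z)/{\rm torsion}$, with cup product $Q$. Let $\Gamma$ be the
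monodromy group of the moduli stack, and let $V=F^2\subset\Lambda_\C$. Then
$\Lambda_\C=V\oplus\bar V$, and both summands are isotropic and
$\Gamma$-invariant. The Hermitian form
$\langle u,u'\rangle=\sqrt{-1}\,Q(u,\bar u')$ has signature $(1,d)$ on $V$. Let
$\mathbb B\subset\PP(V)$ be the ball of positive lines.

The lines $H^{3,0}$ obtained by parallel transport from the points of $\M$ form a
subset $\Omega\subset\mathbb B$. It is open, by the local Torelli theorem. Since
$\M$ is compact, $\Omega=\Gamma\cdot K$ for a compact set $K\subset\Omega$. For some
$\varepsilon>0$, the $\varepsilon$-neighborhood of $K$ in the invariant metric of
$\mathbb B$ lies in $\Omega$. So $\Omega$ contains its own
$\varepsilon$-neighborhood, and $\Omega=\mathbb B$. Thus the image of $\Gamma$ is a
cocompact lattice in $PU(1,d)$.

By the Borel density theorem, $V$ is an irreducible representation of $\Gamma$,
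and since $d\geq2$ it is not isomorphic to $V^*\cong\bar V$. The commutant of
$\Gamma$ in ${\rm End}(\Lambda_\Q)$ therefore becomes $\C$ after tensoring with
$\mathbb R$, so it is an imaginary quadratic field. Choose a nonzero purely imaginary
element $\theta$ in it. For a real vector $v=u+\bar u$ with $u\in V$, the rational
quadratic form $Q(v,\theta v)$ is a fixed nonzero multiple of $\langle u,u\rangle$.
It is indefinite and has more than four variables. By Meyer's theorem there is a
nonzero $v\in\Lambda$ with $\langle u,u\rangle=0$.

At the point of $\mathbb B$ spanned by a unit vector $x$, the Hodge norm of this
$v$ is a constant multiple of $|\langle u,x\rangle|$. It tends to zero as $[x]$
tends to $[u]\in\partial\mathbb B$ along a geodesic. On the other hand, the Hodge
norms of the nonzero vectors of $\Lambda$ have a positive lower bound over $K$, and
hence over $\Gamma\cdot K=\mathbb B$. This is a contradiction.
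\qed

\section{Curves of Genus Four}\label{sec4}

We recall the geometry of a non-hyperelliptic curve $C$ of genus four
\cite[Chapter IV, \S5]{Ha}. Its canonical model in $\PP^3$ is the complete
intersection of a cubic and a unique quadric $W$, which is either smooth or a cone.
In the second case $C$ misses the vertex. The curve has two pencils of degree three
if $W$ is smooth and one if $W$ is a cone. They have no base points, and they are
cut out by the rulings of $W$.

Let $Z\to W$ be the minimal resolution, so that $Z$ is the Hirzebruch surface
$\mathbb F_0$ or $\mathbb F_2$. If $H$ is the hyperplane class, then
\begin{equation}\label{quadric}
K_Z\sim-2H,\qquad C\sim3H.
\end{equation}

\begin{proposition}\label{K3four}
There are a normal irreducible variety $B$, a finite surjective morphism
$\rho:B\to M_4^\circ$, and an admissible family $(\cS,\alpha)$ of K3 surfaces over
$B$ with the following property. For each $b\in B$, the fixed locus in $S_b$ is the
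curve $C_b$ with moduli point $\rho(b)$, and $S_b/\alpha$ is the surface $Z$
attached to $C_b$.
\end{proposition}

{\bf Proof.} In the course of the proof we replace $B$ several times by a finite
surjective cover. Each time we pass to the normalization of a dominating
component.

Start with the cover of $M_4^\circ$ given by level three structures, which carries
a family of curves $\pi:\cC\to B$. Passing to the scheme of Weierstrass points, we
may assume that $\pi$ has a section, so that a Poincar\'e bundle exists. The line
bundles of degree three with two independent sections form a closed subset of the
relative Picard scheme, finite and surjective over $B$. Passing to it, we get a line
bundle $A$ on $\cC$ which gives a pencil of degree three on every fiber. By
Grauert's theorem $\pi_*A$ is a vector bundle of rank two. It defines a
$\PP^1$-bundle $\mathcal P\to B$ and a finite flat map $\phi:\cC\to\mathcal P$ of
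degree three.

Let $\mathcal P'\to B$ be the $\PP^3$-bundle containing the canonical models. By
Riemann-Roch, every fiber of $\phi$ spans a line in the corresponding $\PP^3$. These
lines form a $\PP^1$-bundle
\[
\cZ\subset\mathcal P\times_B\mathcal P'
\]
over $\mathcal P$, which contains $\cC$. For each $b$ the lines make up a ruling of
the quadric, so the fiber of $\cZ\to B$ is the surface $Z$ attached to $C_b$. Thus
$\cZ\to B$ is a family, and $\cC\subset\cZ$ is a divisor which is smooth over $B$.

By~\eqref{quadric}, $\mathcal O(\cC-3H)$ is trivial on each fiber. So it is the
pull-back of a line bundle on $B$. After a further finite cover, this line bundle
has a cube root. (Write it as a quotient of two very ample bundles, and pull back
the maps which cube the coordinates of the two projective spaces.) We can then form
the cyclic triple cover $\cS\to\cZ$ branched along $\cC$. It is a family over $B$.
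By~\eqref{quadric} its fibers have canonical class $-2H+2H=0$, and their Euler
characteristic is $3\cdot4-2\cdot(-6)=24$. So they are K3 surfaces. One of the two
generators of the deck group has normal eigenvalue $\zeta$ along $\cC$, and we take
it as $\alpha$.
\qed

\medskip

The following lemma will show that the moduli map is proper. In it, $(\Delta,0)$
is a smooth pointed curve.

\begin{lemma}\label{limit}
Let $\cS\to\Delta$ be a family of surfaces with an automorphism $\alpha$ of order
three over $\Delta$. Suppose that the fibers over $\Delta\setminus\{0\}$ are as in
Proposition~\ref{K3four}. Then the fixed locus of $\alpha$ is smooth over $\Delta$,
and its fiber $C_0$ is a non-hyperelliptic curve of genus four.
\end{lemma}

{\bf Proof.} An automorphism of finite order over $\Delta$ can be linearized in
the fiber direction near each fixed point (see Appendix~\ref{app}). Hence its fixed
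locus is smooth and proper over $\Delta$, and $C_0$ is a smooth connected curve of
genus four. Near $C_0$ the automorphism is a reflection, so $\cS/\alpha\to\Delta$ is
smooth.

The central fiber $Z_0$ of $\cS/\alpha$ is a deformation of a quadric. It is
therefore a Hirzebruch surface $\mathbb F_k$ with $k$ even. The relations
$3K+2C\equiv0$ and $C^2=18$ hold on the general fiber, and hence on $Z_0$. The
irreducible curve $C_0$ has positive self-intersection, so it is nef. Then
$-K_{Z_0}$ is nef, and $k=0$ or $2$.

Consequently $H=-\frac12K_{Z_0}$ maps $Z_0$ onto a quadric, and this map contracts
at most the $(-2)$-curve. The curve $C_0\sim3H$ is disjoint from the $(-2)$-curve,
so $H$ embeds it. By adjunction $K_{C_0}=H|_{C_0}$. Thus the canonical bundle of
$C_0$ is very ample.
\qed

\medskip

{\bf Proof of Theorem~\ref{four}.} Let $\X_n\to B$ be obtained from the family of
Proposition~\ref{K3four}. Its fibers are Calabi-Yau $n$-folds. The automorphisms
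$\alpha_n$ and $\tau_n$ generate a finite group. Taking the tensor product of the
translates of a relatively ample bundle, we get a polarization which is invariant
under this group. Let $\mu:B\to\M$ be the moduli map.

We first show that $\mu$ has finite fibers. By Lemma~\ref{recover}, the curve $C_b$
is a connected component of the fixed locus of a subgroup of
${\rm Aut}(X_b,L_b)$. This group is finite. So the point $\mu(b)$ leaves only
finitely many possibilities for $\rho(b)$, and hence for $b$.

Next we show that $\mu$ is proper. Let $f:\Delta\setminus\{0\}\to B$ be a morphism
such that $\mu\circ f$ extends to $\Delta$. We must extend $f$, and for this we may
shrink $\Delta$ and make a finite base change. We may therefore assume that
$f^*\X_n$ extends to a family $\X\to\Delta$ of polarized Calabi-Yau manifolds. Since
$\alpha_n$ and $\tau_n$ preserve the polarization, they extend to $\X$. This is the
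separatedness of the moduli stack, due to Matsusaka and Mumford~\cite{MM}.

The fixed locus of $\tau_n$ in $\X$ is smooth and projective over $\Delta$. By
Lemma~\ref{recover}, one of its components is an $\alpha_n$-invariant family of
surfaces which extends $(f^*\cS,\alpha)$. Lemma~\ref{limit} now shows that
$\rho\circ f$ extends to a morphism $\Delta\to M_4^\circ$. As $\rho$ is finite, $f$
extends.

Thus $\mu$ is finite, and $\mu(B)$ is a closed subvariety of $\M$ of dimension
nine. Here $g=4$ and $e=-6$. If $n\geq4$, then $\dim\M=9$ by~\eqref{dim} and
Proposition~\ref{hodge}(2). Since $\M$ is irreducible, $\mu$ is surjective. If $n=3$,
the same proposition gives $h^{2,1}=9+24=33$ and $\chi=-48$, so that $h^{1,1}=9$.
\qed

\medskip

{\bf Proof of Corollary~\ref{connect}.} By Theorem~\ref{four}, it suffices to find an
irreducible complete curve in $B$ through any given finite set of points. We use the
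classical argument with the Satake compactification; compare~\cite[Chapter 2]{HM}.

Let $M_4^*$ be the closure of $M_4$ in the Satake compactification of the moduli
space of principally polarized abelian four-folds. It is projective of dimension
nine. The points of $M_4^*\setminus M_4$ correspond to products of Jacobians of
curves of genus less than four, with total genus at most four. They form a set of
dimension $6+1=7$. The hyperelliptic locus also has dimension seven. Hence
$M_4^*\setminus M_4^\circ$ has dimension seven.

Let $B^*$ be the normalization of $M_4^*$ in the function field of $B$. Since $B$
is normal and $\rho$ is finite, $B$ is the inverse image of $M_4^\circ$ in $B^*$. So
$\dim(B^*\setminus B)=7$. Blow up the given points of $B$ in $B^*$, and intersect
eight general very ample divisors on the blow-up. By Bertini's theorem the result is
an irreducible complete curve. It misses $B^*\setminus B$. It meets the exceptional
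divisor over each of the given points, because that divisor has dimension eight,
and it is not contained in any of them. Its image in $B$ is the required curve.

A plurisubharmonic function is constant on each irreducible complete curve. Any two
points of $\M$ lie on such a curve, so the function is constant on $\M$. This
applies to the real and imaginary parts of a holomorphic function.
\qed

\begin{remark}
The variety $B$ is not complete and $\mu$ is finite, so these moduli spaces are not
compact. For $n=3$ the complete curves just constructed fill a nine-dimensional
subvariety of a moduli space of dimension $33$. The other $24$ directions come from
the terms $a\neq0$ in~\eqref{orb}, which no longer contribute when $n\geq4$. We do
not know whether the moduli space of a Calabi-Yau three-fold can be covered by
complete curves.
\end{remark}

\appendix
\section{Crepant Resolutions in Families}\label{app}

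In this Appendix we prove Lemma~\ref{step}. For a single manifold the construction
is in~\cite[\S3]{CH}. We need to know that it commutes with passage to the fibers,
so we give the local computation in full.

Let $\X\to B$ be a smooth morphism, let $\alpha$ be an automorphism of finite order
over $B$, and let $p$ be a fixed point. Choose functions near $p$ which restrict to
coordinates on the fiber, and whose differentials at $p$ along the fiber are
eigenvectors of $\alpha$. Project each function to the corresponding eigenspace of
$\alpha^*$. The new functions still restrict to coordinates on the fiber. They
identify a neighborhood of $p$ with the product of an open set of $B$ and a
polydisk, with $\alpha$ acting diagonally on the polydisk and trivially on the first
factor. In particular, the fixed locus is smooth over $B$.

\medskip

{\bf Proof of Lemma~\ref{step}.} Put $\gamma=(\alpha,\beta^{-1})$. Away from
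$\X^\alpha\times E^\beta$ it acts freely, so there the quotient is smooth over $B$.
Suppose that the image of such a point $(p,q)$ is fixed by $\alpha'$. Then
$(\alpha p,q)=(\alpha^kp,\beta^{-k}q)$ for some $k\in\{0,1,2\}$. If $k=0$, then
$p\in\X^\alpha$ and $\alpha'$ is locally $(\alpha,1)$. If $k=1$, then $q\in E^\beta$
and $\alpha'$ is locally $(1,\beta)$. The case $k=2$ would force both $p$ and $q$ to
be fixed. So the eigenvalues of $\alpha'$ at these points are admissible.

Near a point of $\X^\alpha\times E^\beta$, use the coordinates above and a linear
coordinate $z$ on $E$. The quotient is then the product of an open set of $B$, a
polydisk on which all the actions are trivial, and an isolated quotient
singularity. The center of the blow-up is the product of the first two factors and
the singular point. It is thus enough to blow up that point. There are two cases.

\smallskip
\emph{Case 1.} The automorphism $\alpha$ acts on one normal coordinate $x$ by
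$\zeta$. Then $\gamma$ acts on $(x,z)$ by $(\zeta,\zeta^2)$, and the singularity is
of type $A_2$. Its blow-up is the minimal resolution, which is crepant. The table
lists the three toric charts and the action of $\alpha'$, which is induced by
$(x,z)\mapsto(\zeta x,z)$.
\[
\begin{array}{c|ccc}
\text{coordinates}&(x^3,\ z/x^2)&(x^2/z,\ z^2/x)&(x/z^2,\ z^3)\\ \hline
\text{eigenvalues}&(1,\zeta)&(\zeta^2,\zeta^2)&(\zeta,1)
\end{array}
\]

\emph{Case 2.} The automorphism $\alpha$ acts on two normal coordinates $x,y$ by
$\zeta^2$. Then $\gamma$ is the scalar $\zeta^2$ on $(x,y,z)$, and the singularity is
the cone over the cubic Veronese surface. Its blow-up is the total space of
$\mathcal O_{\PP^2}(-3)$, which is crepant. Now $\alpha'$ is induced by
$(x,y,z)\mapsto(\zeta^2x,\zeta^2y,z)$.
\[
\begin{array}{c|ccc}
\text{coordinates}&(x^3,\ y/x,\ z/x)&(y^3,\ x/y,\ z/y)&(z^3,\ x/z,\ y/z)\\ \hline
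\text{eigenvalues}&(1,1,\zeta)&(1,1,\zeta)&(1,\zeta^2,\zeta^2)
\end{array}
\]

In every chart $\alpha'$ is diagonal with admissible eigenvalues, and it has fixed
points. So $\X'\to B$ is smooth, and its fibers are the crepant resolutions of the
fibers of the quotient. It is projective, being a blow-up of a finite quotient of a
projective family.

Finally, let $\sigma$ be a generator of $\omega_{\X/B}$ over an open set of $B$. The
form $\sigma\wedge dz$ is invariant under $\gamma$. Since the resolution is crepant,
it gives a generator of $\omega_{\X'/B}$ over the same open set. Hence the fibers of
$\X'$ have trivial canonical bundle, and $\lambda(\X')\cong\lambda(\X)$.
\qed

\end{document}
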